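# Bloch–Kato Selmer groups of hyperelliptic curves in every depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\geq 2$ we construct, over a fixed number field, a Zariski dense set of hyperelliptic curves of genus $g$ with open $2$-adic Galois image for which $H^1_f(K,(V_2J)^{\otimes n})$ has the dimension predicted by Bloch and Kato for all $n\geq 2$. This includes the Selmer group attached to $\mathrm{CH}^2(J,1)$. We also prove Jannsen's conjecture at $2$ for all powers of these curves, and show that their Selmer varieties are affine spaces of the expected dimension in every depth. All of this follows from a single $2$-descent over the field $K(J[2^\infty])$.

## 1. Introduction

Let $Y$ be a smooth projective variety over a number field $L$, and let $p$ be a prime. The conjectures of Bloch and Kato [BK90, FPR94] predict that
$$H^1_f\big(L,H^i(Y_{\overline L},\mathbb{Q}_p(j))\big)=0\qquad\text{whenever } 2j\leq i. \tag{1.1}$$
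By Poitou–Tate duality, each case of (1.1) determines the dimension of a second Selmer group. When $Y=J$ is the Jacobian of a curve $X$ and $(i,j)=(2,1)$, this group is $H^1_f(L,\wedge^2V_pJ)$, which is attached to the higher Chow group $\mathrm{CH}^2(J,1)$. More generally, the case $Y=X^n$, $(i,j)=(n,1)$ governs the $n$th step of the Chabauty–Kim method [Kim09].

Few cases of (1.1) are known. Soulé [Sou79] settled $i=0$, and automorphic methods reach particular representations, such as the adjoint of certain modular abelian surfaces [CGH19]. For hyperelliptic curves, Dogra [Dog23, Dog24] and Berry [Ber25] bound $H^1_f(\mathbb{Q},\wedge^2V_2J)$ by an explicit $2$-descent, one curve at a time, and Berry [Ber26] treats depth $3$. Building on [CK10], Zehavi [Zeh26] shows, for curves over $\mathbb{Q}$ and odd good $p$, that the second Galois cohomology in depth $n$ is asymptotically small compared with the dimension of the representation. This proves Kim's dimension inequality in large depth, but does not give (1.1) in any depth.

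We know of no earlier example of a curve of genus at least $2$ with $\mathrm{End}(J_{\overline L})=\mathbb{Z}$ for which (1.1) was established in all depths. We construct such curves in every genus.

**Theorem A** (Proposition 3.6, Theorem 4.4, Corollary 4.5). *Let $g\geq2$. There exist a totally imaginary number field $K$ and a Zariski dense set $\mathcal{A}\subset\mathcal{O}_K^{2g+1}$ such that, for $a\in\mathcal{A}$, the curve*
$$X:\ y^2=\prod_r(x-a_r)$$
*has good ordinary reduction above $2$, its Jacobian $J$ has open Galois image in $\mathrm{GSp}_{2g}(\mathbb{Z}_2)$, and the following holds. For every finite extension $L/K$ inside $K(J[2^\infty])$ and every $m\geq1$,*
$$H^1_f\big(L,H^i(X^m_{\overline K},\mathbb{Q}_2(j))\big)=0\qquad\text{whenever }3j\leq i+1.$$
*In particular,*
$$\dim H^1_f(L,\wedge^2V_2J)=\tfrac12g^2[L:\mathbb{Q}]-1,$$
$$\dim H^1_f\big(L,(V_2J)^{\otimes n}\big)=(2^{n-1}-1)g^n[L:\mathbb{Q}]\qquad(n\geq3).$$
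*Among the tuples of size at most $N$, the proportion lying in $\mathcal{A}$ is $\gg(\log N)^{-g(2g+1)}$.*

The same curves satisfy Jannsen's conjecture [Jan89, Conjecture 1] at $2$ in its full range, together with an analogue of Leopoldt's conjecture.

**Theorem B** (Theorem 4.6). *Let $X$ and $L$ be as above, and let $S$ be a finite set of primes of $L$ containing those above $2$ and those of bad reduction. Then, for all $m$,*
$$H^2\big(G_{L,S},H^i(X^m_{\overline K},\mathbb{Q}_2(j))\big)=0\qquad\text{if } i+1<j\ \text{ or }\ i+1>2j.$$
*Moreover, $H^1_f(L,M)\to\bigoplus_{v\mid2}H^1(L_v,M)$ is injective for every algebraic representation $M$ of $\mathrm{GSp}(V_2J)$.*

Define integers $u_n$ and $f_n$ by $\prod_n(1-t^n)^{u_n}=1-2gt+t^2$ and $\prod_n(1-t^n)^{f_n}=1-gt$.

**Theorem C** (Theorem 5.1). *For $X$ as above and every $n\geq1$, the depth $n$ Selmer variety of $X/K$, with trivial local conditions away from $2$, is an affine space of dimension*
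$$\dim H^1_f(K,V_2J)+[K:\mathbb{Q}]\sum_{m=2}^n\left(\tfrac12u_m-f_m\right),$$
*and its localisation map at the primes above $2$ is injective.*

These theorems fall short of the general conjecture. The field $K$ is built for the purpose and has large degree, so we obtain nothing over $\mathbb{Q}$ or for a curve given in advance. We do not treat odd $p$, the range $(i+1)/3<j\leq i/2$ of (1.1), or the surjectivity of étale regulators.

### 1.1. $2$-descent over the division field

Put $K_\infty=K(J[2^\infty])$. Restricting a Selmer class to $K_\infty$ and reducing modulo $2$ gives a homomorphism to $J[2]^{\otimes i}$. As in [Ber25], ordinary reduction constrains this homomorphism at each prime above $2$.

We divide these primes into three colours and arrange that the kernels of reduction in $J[2]$ for different colours are complementary. The three constraints are then linearly independent, simultaneously in all tensor powers. A nonzero Selmer class therefore produces a quadratic extension of $K_\infty$ that is unramified away from $2$ and split at the primes of two colours. Those primes account for at least $5/8$ of $[K:\mathbb{Q}]$, while the units account for only $1/2$. This leaves room to exclude all such extensions.

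The exclusion follows the classical separation of genus and central extensions [Frö83]. For the central extensions we use the presentation of the level $2$ symplectic group due to Brendle, Margalit and Putman [BMP15].

Two other ideas are borrowed. Deducing the vanishing of $H^2$ from the structure of a pro-$p$ Galois group goes back to the regular prime examples of [Jan89] and to the theory of $p$-rational fields [MN90], whose primitive sets are the model for our admissible sets. Combining descent with Kai's theorem [Kai23] on prime values of linear forms is due to Koymans and Pagano [KP24].

Section 2 collects preliminaries, and Section 3 constructs $K$ and the curves. Section 4 proves Theorems A and B, and Section 5 proves Theorem C.

### 1.2. Notation and conventions

Fix $g\geq2$, and write $\zeta=\sqrt{-1}$ and $b=\tfrac12g(g+1)+2$. A prime is *odd* if it does not divide $2$. We identify $H^1(L,\mathbb{F}_2)$ with $L^\times\otimes\mathbb{F}_2$. Classes in $H^1_f$ are unramified at odd primes and crystalline above $2$.

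The coordinates $a_r$ are indexed by $\mathcal{I}=\mathbb{Z}/(2g+1)$. For a two-element subset $e=\{r,s\}$ of $\mathcal{I}$, put $\delta_e(a)=a_r-a_s$, with a fixed choice of sign.

## 2. Preliminaries in Galois cohomology

### 2.1. Square classes

Let $L$ be totally imaginary. Let $\mathcal{E}(L)\subset L^\times\otimes\mathbb{F}_2$ consist of the classes with even valuation at every odd prime, and put
$$\mathcal{H}(L)=\bigoplus_{v\mid2}L_v^\times\otimes\mathbb{F}_2.$$
The sum of the Hilbert symbols is a perfect pairing on $\mathcal{H}(L)$. Call $L$ *regular* if $\mathcal{E}(L)\to\mathcal{H}(L)$ is injective. By class field theory, this holds exactly when $\mathrm{Pic}\,\mathcal{O}_L[\frac12]$ has odd order.

If $L$ is regular, then for each odd prime $w$ there is a class $\varpi_w\in L^\times\otimes\mathbb{F}_2$ with odd valuation at $w$ and even valuation at the other odd primes. It is unique modulo $\mathcal{E}(L)$. Write $[w]$ for its image in $\mathcal{H}(L)/\mathcal{E}(L)$.

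**Lemma 2.1.** *Suppose $L$ is regular.*

1. *We have $\mathcal{E}(L)=\mathcal{E}(L)^\perp$.*
2. *A class $x\in\mathcal{E}(L)$ is orthogonal to $[w]$ if and only if it is a square at $w$.*
3. *The classes $[w]$ are equidistributed in $\mathcal{H}(L)/\mathcal{E}(L)$. If $L$ has odd class number, this remains true for the primes in a given ideal class.*

*Proof.* If $L$ has $s$ primes above $2$, then $\dim\mathcal{E}(L)=\frac12[L:\mathbb{Q}]+s$ and $\dim\mathcal{H}(L)=[L:\mathbb{Q}]+2s$. Hilbert reciprocity now gives (1) and (2). These identify $[w]$ with the Frobenius of $w$ in $L(\sqrt{\mathcal{E}(L)})/L$. This extension is linearly disjoint from any extension of odd degree, so (3) follows from Chebotarev's theorem. ∎

### 2.2. The universal curve and central extensions

Let $\mathcal{C}\subset\mathbb{A}^{\mathcal{I}}$ be the complement of the hyperplanes $\delta_e=0$, over $\mathbb{Z}[\zeta,\frac12]$. It parametrises the curves $X_a:y^2=\prod_r(x-a_r)$, with Jacobians $J_a$. With $\mu$ the similitude character, put
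$$G=\{A\in\mathrm{GSp}_{2g}(\mathbb{Z}_2):A\equiv1\bmod2,\ \ \mu(A)\equiv1\bmod4\},\qquad G^0=G\cap\mathrm{Sp}_{2g}(\mathbb{Z}_2).$$
The group $G$ is a $2$-adic analytic pro-$2$ group, so $H^2(G,\mathbb{F}_2)$ is finite. The Tate module of the family gives a representation $R:\pi_1(\mathcal{C})\to G$. Its specialisation at $a$ is the Galois representation $\rho_a$ on $T_2J_a$.

The fundamental group of $\mathcal{C}(\mathbb{C})$ is the pure braid group $P_{2g+1}$. For $I\subset\mathcal{I}$ of odd cardinality, let $\tau_I$ be the Dehn twist about a curve enclosing exactly the points indexed by $I$. It is well defined up to conjugacy.

**Theorem 2.2** ([A'C79], [BMP15, Theorem C]). *Monodromy maps $P_{2g+1}$ onto the level $2$ congruence subgroup $\mathrm{Sp}_{2g}(\mathbb{Z})[2]$. The kernel is normally generated by the elements $\tau_I^2$ with $|I|$ odd.*

For the rest of this subsection, let $K$ be a number field containing $\zeta$ in which $\zeta$ is not a square. Theorem 2.2 shows that $R(\pi_1(\mathcal{C}_{\overline K}))=G^0$ and $R(\pi_1(\mathcal{C}_K))=G$. Since $\mathrm{Pic}\,\mathcal{C}_K=0$, there are maps
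$$H^2(G,\mathbb{F}_2)\longrightarrow H^2(\pi_1(\mathcal{C}_K),\mathbb{F}_2)\hookrightarrow H^2(\mathcal{C}_K,\mu_2)=\mathrm{Br}(\mathcal{C}_K)[2].$$
Thus every central extension $\widetilde G$ of $G$ by $\mathbb{F}_2$ determines a Brauer class $\alpha(\widetilde G)$.

**Lemma 2.3.**

1. *As a subgroup of $H^1(\mathcal{C}_K,\mathbb{F}_2)$, the group $H^1(G,\mathbb{F}_2)$ is spanned by $\zeta$ and the $\delta_e$.*
2. *Suppose that $\alpha(\widetilde G)=0$ and that, for each $I$ of odd cardinality, $R(\tau_I)$ has a lift to $\widetilde G$ whose square is trivial. Then $\widetilde G$ splits.*

*Proof.* (1) The $2$-descent map of [Sch95] sends the $2$-torsion point $(a_r,0)-\infty$ to a tuple with entry $a_r-a_s$ at each $s\neq r$. Hence the $\delta_e$ are squares in the $4$-division field, and so define characters of $G$. Now $H^1(\mathcal{C}_K,\mathbb{F}_2)$ is spanned by the $\delta_e$ and the constants. A constant class that comes from $G$ factors through $G/G^0=1+4\mathbb{Z}_2$, whose quadratic character is $\zeta$.

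(2) As $\alpha(\widetilde G)=0$, there is a lift $\widetilde R:\pi_1(\mathcal{C}_K)\to\widetilde G$ of $R$. The two lifts of an element of $G$ have the same square, so $\widetilde R(\tau_I^2)=1$. By Theorem 2.2, the restriction of $\widetilde R$ to $P_{2g+1}$ factors through $\mathrm{Sp}_{2g}(\mathbb{Z})[2]$.

Since $g\geq2$, the congruence subgroup property [BMS67] identifies the profinite completion of this group with $G^0\times\prod_{\ell\neq2}\mathrm{Sp}_{2g}(\mathbb{Z}_\ell)$. The factors with $\ell\neq2$ are generated by transvections, so they have no nontrivial pro-$2$ quotient. Therefore $N=\widetilde R(\pi_1(\mathcal{C}_{\overline K}))$ maps isomorphically onto $G^0$.

The subgroup $N$ is normal in $\widetilde G$, because $\widetilde G$ is generated by the image of $\widetilde R$ and the central $\mathbb{F}_2$. The quotient $\widetilde G/N$ is a central extension of $G/G^0\cong\mathbb{Z}_2$ by $\mathbb{F}_2$, and hence splits. This gives a retraction $\widetilde G\to\mathbb{F}_2$. ∎

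We will enforce the hypotheses of Lemma 2.3(2) through conditions at odd primes.

**Lemma 2.4.**

1. *Let $|I|$ be odd. For all but finitely many $w$, there is a nonempty open set of integral points $a\in\mathcal{C}(K_w)$ for which the image of inertia under $\rho_a$ is generated by a $G$-conjugate of $R(\tau_I)$.*
2. *Let $\alpha\in\mathrm{Br}(\mathcal{C}_K)[2]$ be nonconstant. For a set of primes $w$ of density at least $\frac12$, there is a nonempty open set of integral points $a\in\mathcal{C}(K_w)$ with $\alpha(a)\neq0$.*

*Proof.* (1) Let $w$ be odd, with uniformiser $\pi$. For $r\in I$ take $a_r=\pi a'_r$, where the $a'_r$ are integral and distinct modulo $\pi$. For $r\notin I$ take units $a_r$ that are distinct modulo $\pi$.

Let $\mathcal{O}$ be the ring of integers of the completed maximal unramified extension of $K_w$. Replacing each $\pi a'_r$ by $ta'_r$ defines a morphism $\mathrm{Spec}\,\mathcal{O}[[t]][1/t]\to\mathcal{C}$. By Abhyankar's lemma, the pro-$2$ fundamental group of the source is $\mathbb{Z}_2(1)$, corresponding to the roots of $t$. Both the inertia group at the point $t=\pi$ and the geometric loop around $t=0$ generate it. This loop is a full twist of the points indexed by $I$, so it is a conjugate of $\tau_I$.

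(2) By purity and the equality $\mathrm{Br}(\mathbb{A}^{\mathcal{I}}_K)=\mathrm{Br}(K)$, the class $\alpha$ has a nonzero residue along some hyperplane $\delta_e=0$. This residue is an étale double cover $Z'\to Z$, where $Z$ is that hyperplane with the other hyperplanes removed.

For almost all $w$ the following holds: if $a$ is integral, reduces to a point $\bar a$ of $Z$, and satisfies $w(\delta_e(a))=1$, then the residue of $\alpha(a)$ is the class of the fibre $Z'_{\bar a}$ [Har94, Corollaire 2.4.3]. It therefore suffices to find $\bar a$ with nonsplit fibre. If $Z'$ is geometrically connected, the Lang–Weil estimates give such a point for almost all $w$. Otherwise $Z'$ comes from a quadratic extension of $K$, and almost every inert $w$ works. ∎

### 2.3. Curves over $2$-adic fields with good ordinary reduction

Identify $J_a[2]$ with the group of even subsets of $\mathcal{I}\cup\{\infty\}$ modulo complementation. For $c\in\{0,1,2\}$, partition $\mathcal{I}\cup\{\infty\}$ into the pair $\{c,\infty\}$ and the pairs $\{r,2c-r\}$ with $r\neq c$. These pairs span a $g$-dimensional subspace $\Lambda_c\subset J_a[2]$.

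The three subspaces are pairwise complementary. Indeed, suppose a subset is a union of pairs for both $c$ and $c'\neq c$. Its intersection with $\mathcal{I}$ is then stable under translation by $2(c-c')$, which generates $\mathcal{I}$. Hence the subset is empty or everything.

**Lemma 2.5.** *Let $k/\mathbb{Q}_2(\zeta)$ be finite and unramified, and let $u\in k^\times\otimes\mathbb{F}_2$ define the unramified quadratic extension. Let $\beta_1,\dots,\beta_g\in\mathcal{O}_k$ have distinct reductions, and let $\gamma_1,\dots,\gamma_g\in\mathcal{O}_k^\times$. Suppose that the $b$ classes*
$$\zeta,\qquad u,\qquad\gamma_l,\qquad\beta_l-\beta_{l'}\quad(l'<l)$$
*are linearly independent, with span $B$. Then for each $c\in\{0,1,2\}$ there is a nonempty open set $O_c$ of integral points of $\mathcal{C}(k)$ such that, for $a\in O_c$:*

1. *$X_a$ has good ordinary reduction, and the kernel of reduction on $J_a[2]$ is $\Lambda_c$;*
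2. *$k(J_a[2^\infty])$ contains the unramified $\mathbb{Z}_2$-extension of $k$;*
3. *the classes in $k^\times\otimes\mathbb{F}_2$ that become squares in $k(J_a[2^\infty])$ are exactly those of $B$.*

*Proof.* Following the description of ordinary reduction in [DM23], take the roots $a_r$ to be $-\frac14$, the $\beta_l$, and the $\beta_l-4\gamma_l$. Put $Q=\prod_l(x-\beta_l)$ and $P=\prod_r(x-a_r)-Q^2/4$. Then $P$ is integral, and $X_a$ has the model $Y^2+QY=P$. With $z=Y/Q$, its reduction is birational to
$$z^2+z=x+\sum_l\frac{\bar\gamma_l}{x-\bar\beta_l}.$$
The right-hand side has $g+1$ simple poles. This curve therefore has genus $g$, and it has $2$-rank $g$ by the Deuring–Shafarevich formula. So the reduction is good and ordinary. The Weierstrass points coalesce in the pairs $\{-\frac14,\infty\}$ and $\{\beta_l,\beta_l-4\gamma_l\}$, and these pairs span the kernel of reduction.

A small perturbation of the roots changes neither the reduction of $P$ nor the square classes of the $\delta_e$. Order the roots so that the pairs are those defining $\Lambda_c$. Then multiply them by $4$, which makes them integral and preserves the isomorphism class of the curve. This defines $O_c$ and proves (1).

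Put $T=T_2J_a$. There is a Galois-stable Lagrangian summand $T^+\subset T$ such that inertia acts on $T^+$ by the cyclotomic character and trivially on $T/T^+$. The Galois image $D$ is a pro-$2$ group, and Frobenius has infinite order on $T/T^+$. This proves (2).

The elements of the inertia subgroup of $D$ with trivial similitude form a closed subgroup of the unipotent radical $\mathbb{Z}_2^{g(g+1)/2}$ of the stabiliser of $T^+$. The image of the similitude character is procyclic, and so is $D$ modulo inertia. Hence $D$ has at most $b$ generators, and $\dim H^1(D,\mathbb{F}_2)\leq b$. On the other hand, $H^1(D,\mathbb{F}_2)$ contains $\zeta$, $u$ and all $\delta_e(a)$, so it contains $B$. This proves (3). ∎

## 3. Construction of the curves

### 3.1. The base field

Put $\kappa=|H^2(G,\mathbb{F}_2)|+2^{2g+1}+g(2g+1)$. This number depends only on $g$, and will bound the number of auxiliary primes.

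**Lemma 3.1.** *There are number fields $F\supset\mathbb{Q}(\zeta)$ of arbitrarily large degree and odd class number in which the prime $(1+\zeta)$ is inert and every odd prime has norm at least $2g+1$.*

*Proof.* Start with $F=\mathbb{Q}(\zeta)$ and repeat the following step. By Dirichlet's theorem for ray classes, choose a prime element $\varpi\in\mathcal{O}_F$ that defines the unramified quadratic extension at the prime above $2$, and is a nonsquare modulo each odd prime of residue characteristic at most $2g$. All these primes are inert in $F(\sqrt\varpi)$. Only $(\varpi)$ ramifies, so the class number stays odd by Iwasawa's theorem [Was97, Theorem 10.4]. ∎

Fix such a field $F$. Let $k$ be its completion at $2$, and put $h=\dim k^\times\otimes\mathbb{F}_2=[F:\mathbb{Q}]+2$. **We assume from now on that $h$ is sufficiently large in terms of $g$.**

The field $F$ is regular, so $\mathcal{E}(F)$ is a subspace of $k^\times\otimes\mathbb{F}_2$ of dimension $h/2$. It contains the nontrivial class $\zeta$. It does not contain $u$, because the class number is odd.

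**Lemma 3.2.** *There are $\beta_l$ and $\gamma_l$ as in Lemma 2.5 for which $B\cap\mathcal{E}(F)=\langle\zeta\rangle$.*

*Proof.* We choose the elements in turn, keeping $u$ and the new classes independent modulo $\mathcal{E}(F)$. At each stage, let $Y$ be the span of $\mathcal{E}(F)$ and the classes already chosen, so that $\dim Y\leq h/2+b$. The units give a subspace of dimension $h-1$, so the $\gamma_l$ can be chosen.

Given $\beta_1,\dots,\beta_{l-1}$, consider the nonempty products $P$ of distinct factors $x-\beta_{l'}$ with $l'<l$. We need $\beta_l$ such that each $P(\beta_l)$ is a unit outside $Y$. Each $P$ is separable modulo the maximal ideal $\mathfrak{m}$, and the residue field is large. So there is a residue disc on which every $P$ and every derivative $P'$ takes unit values.

Each $P$ maps this disc isometrically onto a coset of $1+\mathfrak{m}$. For Haar-random $\beta$ in the disc, $P(\beta)$ is therefore uniformly distributed in $\mathcal{O}_k^\times\otimes\mathbb{F}_2$. The probability that some $P(\beta)$ lies in $Y$ is at most $2^g\cdot2^{b+1-h/2}<1$. ∎

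Fix $B$ as in Lemma 3.2. If the prime above $2$ splits completely in $L/F$, then each completion $L_v$ with $v\mid2$ equals $k$. We say that a set $\Sigma$ of primes of $L$ above $2$ is *separating* if
$$\{x\in\mathcal{E}(L):x_v\in B\text{ for all }v\in\Sigma\}=\langle\zeta\rangle.$$
If a separating set exists, then $L$ has odd class number, since $u\in B$ and $\zeta\notin\langle u\rangle$. In particular, $L$ is regular.

**Lemma 3.3.** *Let $L$ be as above, with $s\leq4$ primes above $2$, and suppose that these primes form a separating set. Then there is a quadratic extension $L'/L$, split at all of them, with the following property. A set of primes of $L'$ above $2$ is separating whenever it meets each of the $s$ fibres and contains at least one whole fibre.*

*Proof.* Write $\mathcal{E}=\mathcal{E}(L)$, $\mathcal{H}=\mathcal{H}(L)$ and $\mathcal{B}=B^s\subset\mathcal{H}$. Since $\mathcal{E}=\mathcal{E}^\perp$ and $\mathcal{E}\cap\mathcal{B}=\langle\zeta\rangle$, the pairing gives a surjection
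$$\theta:\mathcal{E}\longrightarrow(\mathcal{B}/\langle\zeta\rangle)^*.$$
For $v\mid2$, let $Y_v=\{x\in\mathcal{E}:x_v\in B\}$. It meets $\mathcal{E}(F)$ in $\langle\zeta\rangle$, so its codimension in $\mathcal{E}$ is at least $h/2-1$.

We first find a subspace $\mathcal{D}\subset\mathcal{E}$ on which $\theta$ is bijective and which meets every $Y_v$ trivially. Lift a basis of the target one vector at a time, avoiding the sum of each $Y_v$ with the span of the previous lifts. A fibre of $\theta$ occupies a proportion at least $2^{-4b}$ of $\mathcal{E}$. The set to be avoided occupies a proportion at most $4\cdot2^{4b+1-h/2}$, which is smaller. So $\mathcal{D}$ exists. Its orthogonal complement $\mathcal{N}=\mathcal{D}^\perp$ contains $\mathcal{E}$ and satisfies
$$\mathcal{N}\cap\mathcal{B}=\langle\zeta\rangle.\tag{3.1}$$

By Lemma 2.1, there are distinct odd primes $w_0,\dots,w_t$ such that $[w_1],\dots,[w_t]$ is a basis of $\mathcal{N}/\mathcal{E}$ and $[w_0]$ is the sum of this basis. Normalise $\varpi_{w_0}$ so that $\Delta=\prod_l\varpi_{w_l}$ is trivial in $\mathcal{H}$, and put $L'=L(\sqrt\Delta)$. The group $\mathcal{E}'$ generated by $\mathcal{E}$ and the $\varpi_{w_l}$ maps onto $\mathcal{N}$, with kernel $\langle\Delta\rangle$.

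Let $\Sigma$ be as in the statement, and let $x\in\mathcal{E}(L')$ lie in $B$ at all primes of $\Sigma$. Its norm $y$ lies in $\mathcal{E}$. As $y$ is a local norm of even valuation at the ramified primes $w_l$, it is a square at each of them. Hence $y\in\mathcal{N}^\perp=\mathcal{D}$ by Lemma 2.1. If $\Sigma$ contains the fibre over $v$, then also $y\in Y_v$. So $y$ is trivial.

By Hilbert's Theorem 90, $x$ comes from a class $x_0\in L^\times\otimes\mathbb{F}_2$. Comparing valuations at the unramified primes gives $x_0\in\mathcal{E}'$. Since $\Sigma$ meets every fibre, the image of $x_0$ in $\mathcal{H}$ lies in $\mathcal{B}$. By (3.1) we have $x_0\in\langle\zeta,\Delta\rangle$, and so $x\in\langle\zeta\rangle$. ∎

Apply Lemma 3.3 three times, starting from $F$, and **let $K$ be the resulting field**. It has eight primes above $2$, which the last step groups into four fibres. Give the primes in these fibres the *colours*
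$$(0,1),\qquad(1,2),\qquad(2,0),\qquad(0,1).$$
Let $\Sigma_c$ be the set of primes above $2$ whose colour is not $c$. Each $\Sigma_c$ is separating, by Lemma 3.3, and omits at most three of the eight primes.

### 3.2. Auxiliary primes

Call a finite set $\mathcal{W}$ of odd primes of $K$ *admissible* if the following holds for each $c$. Every $x\in K^\times\otimes\mathbb{F}_2$ that has even valuation at the odd primes outside $\mathcal{W}$, and lies in $B$ at all primes of $\Sigma_c$, belongs to $\langle\zeta\rangle$. The empty set is admissible.

**Lemma 3.4.** *Let $\mathcal{W}$ be admissible, with $|\mathcal{W}|\leq\kappa$. The primes $w$ for which $\mathcal{W}\cup\{w\}$ is not admissible have relative upper density at most $\frac38$ in each ideal class.*

*Proof.* Suppose that $x$ and $c$ witness the failure for $\mathcal{W}\cup\{w\}$. Then $x$ has odd valuation at $w$. Hence $[w]$ lies in the subspace of $\mathcal{H}(K)/\mathcal{E}(K)$ spanned by the $[w']$ with $w'\in\mathcal{W}$ and the image of
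$$\bigoplus_{v\in\Sigma_c}B\ \oplus\bigoplus_{v\mid2,\ v\notin\Sigma_c}k^\times\otimes\mathbb{F}_2.$$
This subspace has dimension at most $\kappa+8b+3h$, and the ambient space has dimension $4h$. Its index is therefore at least $8$. Apply Lemma 2.1(3) for each of the three colours. ∎

We use the following analogue for number fields of the theorem of Green, Tao and Ziegler. Put $d=[K:\mathbb{Q}]$ and fix a norm on $K\otimes\mathbb{R}$. Let $\Lambda_K(x)$ be $\log\mathrm{N}\mathfrak{p}$ if $(x)$ is a positive power of a prime $\mathfrak{p}$, and $0$ otherwise.

**Theorem 3.5** ([Kai23, Theorem 1.1]). *Let $\psi_1,\dots,\psi_t\in\mathcal{O}_K[x_1,\dots,x_s]$ have degree one and pairwise linearly independent linear parts. Suppose that no prime divides $\prod_l\psi_l(x)$ for all $x\in\mathcal{O}_K^s$. Then, for some $C>0$,*
$$\sum_{\|x\|\leq N}\ \prod_l\Lambda_K(\psi_l(x))\sim CN^{sd}.$$

**Proposition 3.6.** *There are an admissible set $\mathcal{W}$ and a Zariski dense set $\mathcal{A}$ of integral points of $\mathcal{C}(K)$ such that each $a\in\mathcal{A}$ has the following properties.*

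1. *At each prime above $2$ of colour $c$, we have $a\in O_c$.*
2. *If $\alpha(\widetilde G)$ is nonconstant, then its value at $a$ is nonzero in $\mathrm{Br}(K)$.*
3. *For each $I$ of odd cardinality, the image under $\rho_a$ of some inertia group at an odd prime is generated by a conjugate of $R(\tau_I)$.*
4. *Each $\delta_e(a)$ has exactly one odd prime factor $\mathfrak{p}_e$ outside $\mathcal{W}$, with multiplicity one, and the $\mathfrak{p}_e$ are distinct.*
5. *The image of $\rho_a$ is $G$.*

*The number of $a\in\mathcal{A}$ with $\|a\|\leq N$ is $\gg N^{(2g+1)d}(\log N)^{-g(2g+1)}$.*

*Proof.* Impose the open conditions (1). We build $\mathcal{W}$ one prime at a time, imposing a nonempty open condition at each new prime. Since $\frac12>\frac38$, Lemmas 2.4 and 3.4 let us add one prime for each nonconstant $\alpha(\widetilde G)$ and one for each $I$, while preserving admissibility. This secures (2) and (3).

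Shrink the open sets so that the valuations of all $\delta_e$ are constant on them. For each $e$, these valuations define an ideal $\mathfrak{m}_e$. By Lemma 3.4, we may add to $\mathcal{W}$ a prime $w_e$ such that $\mathfrak{m}_ew_e=(m_e)$ is principal. At $w_e$ we require that $\delta_e$ have valuation $1$ and that the other differences be units. At most $\kappa$ primes have been used in total.

Let $S_0$ consist of $\mathcal{W}$ and the primes above $2$. Choose $a^0\in\mathcal{O}_K^{\mathcal{I}}$ satisfying all the local conditions. Choose $q\in\mathcal{O}_K$ that is a unit outside $S_0$ and highly divisible by each prime of $S_0$. Then every $a=a^0+qx$ with $x\in\mathcal{O}_K^{\mathcal{I}}$ satisfies the local conditions, and the polynomials
$$\psi_e(x)=\delta_e(a^0+qx)/m_e$$
are integral and take unit values at $S_0$. A prime outside $S_0$ has norm at least $2g+1$, so the $a_r$ can be made distinct modulo that prime. Theorem 3.5 therefore applies to the $\psi_e$.

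There are $O(N^{d/2})$ proper prime powers of norm $O(N^d)$, and an ideal has $O((\log N)^d)$ generators of size $O(N)$. So the terms in which some $(\psi_e(x))$ is a proper prime power, or in which two of these ideals coincide, are negligible. Let $\mathcal{A}$ consist of the points $a$ given by the remaining nonzero terms. This gives (4) and the lower bound. A hypersurface contains only $O(N^{2gd})$ integral points of size at most $N$, so $\mathcal{A}$ is Zariski dense.

By (4), the classes $\zeta$ and $\delta_e(a)$ are independent in $K^\times\otimes\mathbb{F}_2$. Lemma 2.3(1) then shows that no nontrivial quadratic character of $G$ kills the image of $\rho_a$. As $G$ is pro-$2$, this proves (5). ∎

## 4. Vanishing theorems

Fix $a\in\mathcal{A}$, and write $X=X_a$, $J=J_a$, $T=T_2J$ and $V=V_2J$. Put $K_\infty=K(J[2^\infty])$ and $\Omega=\mathrm{Gal}(\overline K/K_\infty)$.

### 4.1. Descent over the division field

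**Theorem 4.1.** *Let $c\in\{0,1,2\}$. No quadratic extension of $K_\infty$ is both unramified at all odd primes and split at all primes above $\Sigma_c$.*

*Proof.* The characters $\Omega\to\mathbb{F}_2$ satisfying these local conditions form a discrete module over the pro-$2$ group $G$. Suppose it is nonzero. It then contains a nonzero invariant element $\psi$, and $\widetilde G=G_K/\ker\psi$ is a central extension of $G$ by $\mathbb{F}_2$.

We first show that $\widetilde G$ splits. By construction $\rho_a$ lifts to $\widetilde G$, so $\alpha(\widetilde G)$ vanishes at $a$. By Proposition 3.6(2), it is constant, and hence zero. Since $\psi$ is unramified at odd primes, the inertia subgroups of $\widetilde G$ at such primes map injectively to $G$. We have $R(\tau_I)^2=1$, so Proposition 3.6(3) shows that $R(\tau_I)$ has a lift with trivial square. Lemma 2.3(2) now applies.

Consequently, $\psi$ extends to a quadratic character of $G_K$, that is, to a class $x\in K^\times\otimes\mathbb{F}_2$. At an odd prime outside $\mathcal{W}\cup\{\mathfrak{p}_e\}_e$, the curve has good reduction. The inertia group there lies in $\Omega$, so $x$ has even valuation. The $\delta_e(a)$ are squares in $K_\infty$. Multiplying $x$ by some of them, we may therefore assume that $x$ also has even valuation at each $\mathfrak{p}_e$.

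For $v\in\Sigma_c$, the splitting condition says that $x$ is a square in $K_v(J[2^\infty])$. Thus $x_v\in B$, by Lemma 2.5(3). Admissibility of $\mathcal{W}$ gives $x\in\langle\zeta\rangle$. But $\zeta$ is a square in $K_\infty$, so $\psi=0$, a contradiction. ∎

From now on, $L$ denotes a finite extension of $K$ inside $K_\infty$. An algebraic representation $M$ of $\mathrm{GSp}(V)$ is a Galois representation on which $\Omega$ acts trivially. A class $\xi\in H^1(L,M)$ therefore restricts to a homomorphism $\xi|_\Omega:\Omega\to M$.

**Proposition 4.2.** *Let $M$ be an algebraic representation of $\mathrm{GSp}(V)$, with a lattice $M_0$. Let $\Phi_0,\Phi_1,\Phi_2$ be subspaces of $M_0/2M_0$ whose sum is direct, and let $\xi\in H^1_f(L,M)$. Suppose that, for each decomposition group $D\subset G_L$ at a prime of colour $c$, there is a subspace $M_D^+\subset M$ such that*

- *$\xi(D\cap\Omega)\subset M_D^+$, and*
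- *the image of $M_D^+\cap M_0$ modulo $2$ lies in $\Phi_c$.*

*Then $\xi=0$.*

*Proof.* Suppose that $\xi|_\Omega\neq0$. Its image is compact, so after scaling $\xi$ it lies in $M_0$ but not in $2M_0$. Let $\bar\xi:\Omega\to M_0/2M_0$ be the reduction.

The three sums $\Phi_0+\Phi_1$, $\Phi_1+\Phi_2$ and $\Phi_2+\Phi_0$ have zero intersection. Hence there are a colour $c$ and a linear form $\phi$ that kills $\Phi_{c'}$ for both $c'\neq c$ and satisfies $\phi\circ\bar\xi\neq0$. The character $\phi\circ\bar\xi$ is unramified at odd primes, because $\xi$ is. By hypothesis it kills the decomposition groups above $\Sigma_c$. This contradicts Theorem 4.1.

So $\xi$ is inflated from the open subgroup $G'=\mathrm{Gal}(K_\infty/L)$ of $G$. By [Laz65], the group $H^1(G',M)$ embeds in $H^1(\mathfrak{gsp}_{2g},M)$. Since $\mathfrak{gsp}_{2g}$ is reductive, the nontrivial irreducible summands of $M$ contribute nothing. For a trivial summand, $H^1(G',\mathbb{Q}_2)$ is spanned by the logarithm of the cyclotomic character. That class is ramified above $2$, so it does not lie in $H^1_f$. Hence $\xi=0$. ∎

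### 4.2. The Bloch–Kato conjecture

**Lemma 4.3.** *Let $j\geq1$ and $i\geq3j-1$. Let $\Phi_c\subset J[2]^{\otimes i}$ be spanned by the pure tensors with at most $j-1$ factors outside $\Lambda_c$. Then the sum $\Phi_0+\Phi_1+\Phi_2$ is direct.*

*Proof.* As the $\Lambda_c$ are pairwise complementary, we may write $J[2]=\mathbb{F}_2^2\otimes Z$ with $\Lambda_c=\ell_c\otimes Z$, where $\ell_0,\ell_1,\ell_2$ are the three lines in $\mathbb{F}_2^2$. It suffices to treat $Z=\mathbb{F}_2$. Let $\lambda_c$ be the linear form with kernel $\ell_c$.

Suppose that $x_0+x_1+x_2=0$, with $x_c\in\Phi_c$ and, say, $x_0\neq0$. Choose a basis $e,e'$ with $e\in\ell_0$. For $A\subset\{1,\dots,i\}$, let $e_A$ be the tensor with $e'$ in the positions of $A$ and $e$ elsewhere. Then $x_0$ is a sum of tensors $e_A$ with $|A|\leq j-1$. Choose $A$ maximal among those that occur.

Let $\phi$ be the tensor product of $\lambda_0$ in the positions of $A$, of $\lambda_1$ in $j$ other positions, and of $\lambda_2$ in the remaining positions. There are at least $j$ remaining positions. Hence $\phi$ kills both $\Phi_1$ and $\Phi_2$. Moreover, $\phi(e_A)=1$, and $\phi(e_{A'})=0$ unless $A'\supset A$. So $\phi(x_0)=1$, a contradiction. ∎

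**Theorem 4.4.** *If $3j\leq i+1$, then $H^1_f(L,H^i(X^m_{\overline K},\mathbb{Q}_2(j)))=0$ for all $m$.*

*Proof.* By the Künneth formula and the Weil pairing, the coefficient representation is a direct sum of summands of
$$M=(V^*)^{\otimes i}(j)=V^{\otimes i}(j-i).$$
Let $\xi\in H^1_f(L,M)$, and put $M_0=T^{\otimes i}(j-i)$.

Let $D\subset G_L$ be a decomposition group at a prime of colour $c$, and let $T^+\subset T$ be its ordinary filtration. By Lemma 2.5(1), $T^+$ reduces to $\Lambda_c$. Let $M_D^+$ be spanned by the pure tensors with at most $j-1$ factors outside $T^+\otimes\mathbb{Q}_2$. Then $M_D^+\cap M_0$ reduces to the subspace $\Phi_c$ of Lemma 4.3. When $j\leq0$, we take $M_D^+$ and $\Phi_c$ to be zero. By Proposition 4.2, it remains to show that $\xi(D\cap\Omega)\subset M_D^+$.

On the graded piece of $M$ with exactly $s$ factors from $T/T^+$, inertia acts by the $(j-s)$th power of the cyclotomic character. So $M'=M/M_D^+$ has an unramified subrepresentation $M''$, possibly zero, such that only negative powers occur in $M'/M''$. It follows that $H^0(D,M'/M'')=0$ and $D_{\mathrm{dR}}(M')=\mathrm{Fil}^0$. The local dimension formula [BK90, Corollary 3.8.4] gives
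$$\dim H^1_f(D,M')=\dim H^0(D,M')=\dim H^0(D,M'')=\dim H^1_{\mathrm{nr}}(D,M'').$$
Hence the injection $H^1_{\mathrm{nr}}(D,M'')\to H^1_f(D,M')$ is bijective, and the image of $\xi$ in $H^1(D,M')$ is unramified.

Its restriction to $D\cap\Omega$ is thus an unramified homomorphism with pro-$2$ image. This homomorphism is trivial by Lemma 2.5(2). ∎

**Corollary 4.5.** *Let $n\geq2$, and let $W$ be a Galois-stable summand of $V^{\otimes n}$. Let $f(W)$ be the dimension of $\mathrm{Fil}^0$ in its de Rham realisation. Then*
$$\dim H^1_f(L,W)=[L:\mathbb{Q}]\left(\tfrac12\dim W-f(W)\right)-\dim H^0(L,W^*(1)).$$

*Proof.* Poitou–Tate duality [FPR94, §II.2.2] gives
$$\begin{aligned}\dim H^1_f(L,W)-\dim H^1_f(L,W^*(1))={}&\dim H^0(L,W)-\dim H^0(L,W^*(1))\\&+[L:\mathbb{Q}]\big(\dim W-f(W)\big)-\sum_{v\mid\infty}\dim H^0(L_v,W).\end{aligned}$$
We have $H^1_f(L,W^*(1))=0$ by Theorem 4.4 with $(i,j)=(n,1)$, and $H^0(L,W)=0$ by weights. Finally, $L$ is totally imaginary. ∎

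We have $f(\wedge^2V)=\binom g2$ and $f(V^{\otimes n})=g^n$. The last term in Corollary 4.5 is $1$ for $\wedge^2V$, and $0$ for $V^{\otimes n}$ with $n\geq3$. This completes the proof of Theorem A.

### 4.3. Jannsen's conjecture

**Theorem 4.6.** *Let $M$ be an algebraic representation of $\mathrm{GSp}(V)$, and let $S$ be as in Theorem B.*

1. *The map $H^1_f(L,M)\to\bigoplus_{v\mid2}H^1(L_v,M)$ is injective.*
2. *The map $H^2(G_{L,S},M)\to\bigoplus_{v\in S}H^2(L_v,M)$ is injective.*
3. *If $i+1<j$ or $i+1>2j$, then $H^2(G_{L,S},H^i(X^m_{\overline K},\mathbb{Q}_2(j)))=0$ for all $m$.*

*Proof.* Part (1) is Proposition 4.2 with all $M_D^+$ and $\Phi_c$ equal to zero. The kernel in (2) is dual to the group of classes in $H^1(G_{L,S},M^*(1))$ that are locally trivial on $S$. That group vanishes by (1).

For (3), by (2) and local duality, it suffices to show that $W=V^{\otimes i}(1-j)$ has no invariants at any $v\in S$. Above $2$ it is crystalline and pure of weight $2j-2-i$, which is nonzero in both ranges.

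At an odd prime, Grothendieck's semistable reduction theory shows that $V$ has Frobenius weights in $[-2,0]$ and satisfies weight-monodromy. Hence all weights of $W$ are at least $2j-2-2i$, and the weights of its inertia invariants are at most $2j-2-i$. The first bound is positive if $i+1<j$, and the second is negative if $i+1>2j$. ∎

## 5. Selmer varieties in the Chabauty–Kim method

Let $U_n$ be the maximal $n$-unipotent quotient of the $\mathbb{Q}_2$-pro-unipotent fundamental group of $X_{\overline K}$, based at $\infty$. Put $U[n]=\ker(U_n\to U_{n-1})$.

By [Lab70], $\bigoplus_nU[n]$ is the free Lie algebra on $V$ modulo the ideal generated by the symplectic class. Thus $U[n]$ is a summand of $V^{\otimes n}$ of dimension $u_n$. The symplectic class has Hodge type $(-1,-1)$, so $\mathrm{Fil}^0$ is a free Lie algebra on $g$ generators, and $f(U[n])=f_n$. The weight bounds in the proof of Theorem 4.6 show that $H^0(K_v,U[n])=0$ at every finite prime $v$.

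Let $S$ consist of the primes of $K$ above $2$ and those of bad reduction. The global and local cohomology sets of $U_n$ are represented by affine schemes [Kim05, Kim09]. For $v\mid2$, the crystalline classes form a subscheme
$$H^1_f(K_v,U_n)\cong\mathrm{Res}_{K_v/\mathbb{Q}_2}\big(U_n^{\mathrm{dR}}/\mathrm{Fil}^0\big),$$
which is a torsor over $H^1_f(K_v,U_{n-1})$ under $H^1_f(K_v,U[n])$ [Kim12, §1]. Define $\mathrm{Sel}(U_n)\subset H^1(G_{K,S},U_n)$ to be the subscheme of classes that are crystalline above $2$ and trivial at the odd primes of $S$.

**Theorem 5.1.** *Put $r=\dim H^1_f(K,V)$. Then $\mathrm{Sel}(U_n)$ is an affine space of dimension $r+d\sum_{m=2}^n(\frac12u_m-f_m)$. The map*
$$\mathrm{Sel}(U_n)\longrightarrow\prod_{v\mid2}H^1_f(K_v,U_n)$$
*is injective, and its image has codimension $(dg-r)+\frac d2\sum_{m=2}^nu_m$, where $dg-r\geq0$.*

*Proof.* At odd primes we have $H^1_f(K_v,U[n])=0$, since there are no local invariants. In particular, $\mathrm{Sel}(U_1)=H^1_f(K,V)$.

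Let $n\geq2$, let $A$ be a $\mathbb{Q}_2$-algebra, and let $\xi\in\mathrm{Sel}(U_{n-1})(A)$. At each $v\in S$, the class $\xi$ has a lift to $U_n$ satisfying the local condition. The obstruction to a global lift lies in $H^2(G_{K,S},U[n])\otimes A$ and is therefore locally trivial. It vanishes by Theorem 4.6(2).

Next, $H^1_f(K,U[n]^*(1))=0$ by Theorem 4.4. Poitou–Tate duality then shows that
$$H^1(G_{K,S},U[n])\longrightarrow\bigoplus_{v\in S}H^1(K_v,U[n])/H^1_f(K_v,U[n])$$
is surjective. So a global lift can be modified to satisfy all the local conditions.

The graded pieces have no invariants, so $H^1(U[n])$ acts simply transitively on the lifts, both globally and locally. Hence $\mathrm{Sel}(U_n)\to\mathrm{Sel}(U_{n-1})$ is a torsor under $H^1_f(K,U[n])$. It is trivial because the base is affine.

The representation $U[n]^*(1)$ has no invariants. This follows from weights if $n\geq3$, and from the irreducibility of $U[2]$ if $n=2$. Corollary 4.5 now gives $\dim H^1_f(K,U[n])=d(\frac12u_n-f_n)$, and the first assertion follows by induction.

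Injectivity follows by induction from Theorem 4.6(1) and the freeness of the local actions. The target has dimension $d\sum_{m=1}^n(u_m-f_m)$, which gives the codimension. The case $n=1$ gives $r\leq dg$. ∎

**Remark 5.2.** In depth $2$ the codimension is at least $\frac12d(2g^2-g-1)$. This exceeds the dimension $d$ of $\mathrm{Res}_{K/\mathbb{Q}}X$. So the dimension inequality holds in depth $2$ for all these curves, with no hypothesis on the Mordell–Weil rank, although their Néron–Severi rank is $1$.
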